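\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.9cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\norm}[1]{\lVert#1\rVert}

\begin{document}

\title[Stochastic flows of Leray solutions]{Stochastic flows of Leray solutions are generically not weakly differentiable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the SDE with additive noise whose drift is a Leray--Hopf solution of the unforced 3D Navier--Stokes equations. We prove that for a Baire generic initial velocity in $H^\alpha$, $0\le\alpha<\frac12$, the stochastic flow of every Leray--Hopf solution almost surely has no Sobolev regularity of any positive order, on any ball and at any positive time. This answers in the negative a question stated by R\"ockner and Zhao, and the range of $\alpha$ is optimal. We also construct a Leray--Hopf solution in the weak Ladyzhenskaya--Prodi--Serrin classes for which the SDE started at the origin has no strong solution.
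\end{abstract}

\maketitle

\section{Introduction}

A Lipschitz vector field generates a Lipschitz flow. A divergence-free Sobolev vector field still generates a unique almost everywhere defined flow, by the theory of DiPerna and Lions \cite{DL}. This flow has a logarithmic regularity \cite{CDL}, but it may fail to lie in any Sobolev space \cite{ACM,Jab}.

Noise improves the situation. Consider the stochastic differential equation (SDE)
\begin{equation}\label{SDE}
dX_t=u(t,X_t)\,dt+dB_t,\qquad X_0=x,
\end{equation}
where $B$ is a standard Brownian motion in $\R^d$. If $u\in L^q_tL^p_x$ with $\frac2q+\frac dp<1$, then \eqref{SDE} has a unique strong solution \cite{KR} and a weakly differentiable flow \cite{FF}. Nam \cite{Nam} extended both statements to the Ladyzhenskaya--Prodi--Serrin (LPS) line
\begin{equation}\label{LPS}
\frac2q+\frac dp=1
\end{equation}
for drifts in the Lorentz space $L^{q,1}_tL^p_x$. For $d\ge3$, Krylov \cite{Kry} then treated time-independent drifts in $L^d$, and R\"ockner and Zhao \cite{RZ} treated $L^q_tL^p_x$ with \eqref{LPS} and $d<p<\infty$.

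A principal motivation for these works is the case where $d=3$ and $u$ solves the Navier--Stokes equations
\begin{equation}\label{NS}
\partial_tu+u\cdot\nabla u+\nabla\pi=\tfrac12\Delta u,\qquad \dv u=0,\qquad u(0)=u_0 .
\end{equation}
For smooth solutions, Constantin and Iyer \cite{CI} found the representation
\begin{equation}\label{CI}
u(t)=\mathbf P\,\E\big[(\nabla X_t^{-1})^T\,u_0\circ X_t^{-1}\big],
\end{equation}
where $\mathbf P$ is the Leray projection (see also \cite{Rez}). One would like to have this Lagrangian description for Leray--Hopf solutions, which exist globally for all data of finite energy but need not satisfy the LPS condition. For such drifts, Zhang and Zhao \cite{ZZ} constructed weak solutions of \eqref{SDE}, and Galeati \cite{Gal} proved uniqueness of trajectories for almost every starting point. Formula \eqref{CI} requires in addition a derivative of the flow. Whether the stochastic flow of a Leray--Hopf solution is weakly differentiable is stated as an open problem in \cite[Section 1.2]{RZ}.

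Two recent works show that strong solvability can fail for suitably designed divergence-free drifts. Hess-Childs and Rowan \cite{HR} gave examples of negative H\"older regularity. Luo and Zhao \cite{LZ} gave an example in $L^\infty_tL^d_x$, of the form $t^{-1/2}V(x/\sqrt t)$ with $V$ a compactly supported differential rotation. In both works the drift is prescribed freely. In \eqref{NS}, only $u_0$ can be chosen.

In this paper, we show that the answer to the above problem is negative, and that the failure is typical. For generic $u_0\in L^2$, neither $X_t$ nor $X_t^{-1}$ is weakly differentiable at any positive time, whichever Leray--Hopf solution is used (see Theorem \ref{thm2}). We also show that ``almost every starting point'' cannot be replaced by ``every starting point'' in the uniqueness theorem of \cite{Gal} (see Theorem \ref{thm1}).

Section \ref{s2} contains the statements. In Section \ref{s3} we construct the Navier--Stokes solutions that we need. Section \ref{s4} deals with the solvability of \eqref{SDE}, and Section \ref{s5} with the regularity of its flow. Some known facts and two auxiliary lemmas are collected in Appendix \ref{sA}.

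From now on $d=3$. We write $x=(x',x_3)$, $r=|x'|$ and $Jx=(-x_2,x_1,0)$, and $(e_r,e_\vartheta,e_3)$ is the cylindrical frame. Axisymmetric fields may have swirl. The $L^p(\R^3)$ norm is $\norm\cdot_p$, the operator norm is $\norm\cdot$, and $C_0$ is the space of continuous functions vanishing at infinity. The notation $f\lesssim g$ stands for $f\le Cg$.

\section{Main results}\label{s2}

A \emph{Leray--Hopf solution} is a weak solution of \eqref{NS} on $[0,\infty)\times\R^3$ that is weakly continuous in $L^2$ and satisfies $\norm{u(t)}_2^2+\int_0^t\norm{\nabla u}_2^2\le\norm{u_0}_2^2$ for all $t$. Its \emph{stochastic flow} $X_t$ is defined, for each path of $B$, by requiring $X_t-B_t$ to be the DiPerna--Lions flow of $u(t,\cdot+B_t)$. The flow $X_{t',t}$ started at time $t'$ is defined likewise, and depends only on the increments of $B$ on $[t',t]$. Up to null sets, these maps are measure-preserving bijections and $X_t=X_{t',t}\circ X_{t'}$.

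Our first result concerns a datum with one singular point.

\begin{theorem}\label{thm1}
Let $\sigma\in(0,1)$. There is a compactly supported divergence-free $u_0$, smooth outside the origin and bounded by $C/|x|$, together with a Leray--Hopf solution $u$ and a time $T>0$, with the following properties.
\begin{enumerate}
\item[(i)] $u$ is smooth on $(0,T]\times\R^3$, and $u\in L^{q,\infty}([0,T],L^p_x)$ whenever $\frac2q+\frac3p=1$ and $3<p\le\infty$.
\item[(ii)] SDE \eqref{SDE} with $x=0$ has a weak solution on $[0,T]$, unique in law. It has no strong solution on any interval $[0,T_0]$. In particular, pathwise uniqueness fails.
\item[(iii)] For each $t\in(0,T]$, almost surely $X_t\notin W^{\sigma,1}(D)$ for every ball $D$ centered at the origin.
\end{enumerate}
\end{theorem}

Thus both main theorems of \cite{Nam} fail at the opposite end of the Lorentz scale, even for solutions of \eqref{NS}. The second result is the main one. Let $H^\alpha_{\dv}$ be the space of divergence-free fields in $H^\alpha(\R^3)$.

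\begin{theorem}\label{thm2}
Let $0\le\alpha<\frac12$. There is a dense $G_\delta$ set $\mathcal G\subset H^\alpha_{\dv}$ such that, for every $u_0\in\mathcal G$ and every Leray--Hopf solution with datum $u_0$, almost surely
\[
X_t\notin W^{\sigma,1}(D)\qquad\text{and}\qquad X_t^{-1}\notin W^{\sigma,1}_{\rm loc}(\R^3)
\]
for all $t>0$, all $\sigma\in(0,1)$ and all balls $D$.
\end{theorem}

In particular, $X_t$ is nowhere of class $W^{1,1}$, $BV$ or H\"older, and the gradient in \eqref{CI} does not exist as a locally finite measure.

\begin{remark}
Theorem \ref{thm2} is false for $\alpha=\frac12$. In that case every Leray--Hopf solution coincides for a short time with the Fujita--Kato solution \cite{FK}, which belongs to $L^4_tL^6_x$. Its flow is then weakly differentiable by \cite[Theorem 1.1]{RZ}. We also stress that the irregularity in our theorems is created at time zero. We make no claim about $X_{t',t}$ with $t'>0$, and none about blow-up for \eqref{NS}.
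\end{remark}

The stretching mechanism is the one used by Luo and Zhao \cite{LZ}. In similarity variables, a fast differential rotation combined with noise has a large Lyapunov exponent (see also \cite{BG}). The natural solution of \eqref{NS} of this kind is the Oseen line vortex, but its datum is not locally square integrable. We open its core into a thin cone, and prove that this datum generates a self-similar solution close to the Oseen vortex, for arbitrarily large circulation. Self-similar solutions with large data exist by \cite{JS1}, but that construction does not describe their profile near the origin. We then insert our solution into an arbitrary smooth flow at an arbitrarily small cost in $H^\alpha$ (Section \ref{s3}).

Next we show that the Lyapunov exponent remains large after this three-dimensional perturbation (Section \ref{s41}). Starting the solution at a small time $\tau$ then gives smooth data whose flows stretch distances by a large power of $1/\tau$. This property passes to all Leray--Hopf solutions with nearby data. It cannot be undone later, even if these solutions become singular, because the noise has by then spread the particles over a region of fixed size. Baire's theorem concludes the proof (Section \ref{s5}).

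\section{Navier--Stokes solutions with a conical vortex}\label{s3}

\subsection{The linearized equation}
Set
\[
\cD F(t)=-\int_0^te^{(t-t')\Delta/2}\,\mathbf P\dv F(t')\,dt' .
\]
A \emph{mild solution} of \eqref{NS} is a solution of $u=e^{t\Delta/2}u_0+\cD(u\otimes u)$. Let $|w|_t=\norm w_2+t^{3/4}\norm w_\infty$, and let $\mathcal Y$ be the space of divergence-free fields in $L^2\cap C_0$, with norm $|\cdot|_1$. For $\frac14\le\kappa\le\frac38$, let $\cX_\kappa(T)$ consist of the continuous maps $w:(0,T]\to\mathcal Y$ with finite norm $\sup_t t^{-\kappa}|w(t)|_t$. We write $\cX_\kappa$ when the time interval is $(0,\infty)$.

The operator $e^{t\Delta/2}\mathbf P\dv$ maps $L^p$ to $L^{\bar p}$, $2\le p\le\bar p\le\infty$, with norm $Ct^{-\frac12-\frac32(\frac1p-\frac1{\bar p})}$. Splitting the time integral at $t/2$, we obtain
\begin{equation}\label{duh}
\norm{\cD F}_{\cX_\kappa(T)}\lesssim\sup_{t\le T}t^{\frac12-\kappa}|F(t)|_t ,
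\end{equation}
uniformly in $T$.

Let $U(t,x)=t^{-1/2}V(x/\sqrt t)$, where the \emph{profile} $V$ is smooth, bounded and divergence-free. Put $\cK_Uw=\cD(U\otimes w+w\otimes U)$ and consider
\begin{equation}\label{lin}
\partial_tw-\tfrac12\Delta w+\mathbf P\dv(U\otimes w+w\otimes U)=0 .
\end{equation}
Define $\cT_U\varphi=4^{3/4}w(4,2\,\cdot)$, where $w$ solves \eqref{lin} with $w(1)=\varphi$. By Gronwall's inequality in $L^2$, followed by Duhamel's formula from $L^2$ to $L^4$ and from $L^4$ to $L^\infty$, we have $|\cT_U\varphi|_1\le C\norm\varphi_2$. Here $C$ depends only on $\norm V_\infty$.

\begin{lemma}\label{inv}
{\rm(i)} If $V\in C_0$, then $I-\cK_U$ is invertible on $\cX_\kappa$ for some $\kappa\in(\frac14,\frac38)$.

{\rm(ii)} Suppose that $V$ is axisymmetric and that $\norm{\cT_U^n}\le C_14^{n/8}$ on the axisymmetric part of $\mathcal Y$. Then $I-\cK_U$ is invertible on the axisymmetric part of $\cX_{1/4}$, with a bound depending only on $C_1$ and $\norm V_\infty$.
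\end{lemma}

\begin{proof}
Given $f\in\cX_\kappa$, write the unknown as $f+w$. We must solve $w=\cK_U(w+f)$, which is \eqref{lin} with the forcing $-\mathbf P\dv(U\otimes f+f\otimes U)$. Let $t_n=4^n$ and $\varphi_n=t_n^{3/4}w(t_n,\sqrt{t_n}\,\cdot)$ for $n\in\mathbb Z$. Solving on each interval $[t_n,t_{n+1}]$ and rescaling, we see that the problem in $\cX_\kappa$ is equivalent to
\[
\varphi_{n+1}=\cT_U\varphi_n+g_n,\qquad \sup_n4^{-\kappa n}|\varphi_n|_1<\infty .
\]
Here $g_n$ is determined by $f$, and $|g_n|_1\lesssim4^{\kappa n}\norm f_{\cX_\kappa}$.

If $\cT_U$ has no spectrum on the circle of radius $4^\kappa$, this recursion has a unique solution. It is obtained by summing over the past on the spectral subspace inside the circle, and over the future on the one outside. In case (ii) it is $\varphi_n=\sum_{j\ge0}\cT_U^jg_{n-1-j}$, which gives the stated bound.

In case (i), let $\cT_0$ correspond to $U=0$. Its powers are bounded on $\mathcal Y$. Up to rescaling,
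\[
(\cT_U-\cT_0)\varphi=-\int_1^4e^{(4-t)\Delta/2}\,\mathbf P\dv(U\otimes w+w\otimes U)\,dt .
\]
In this integral, remove the times close to $4$ and cut off $U$ outside a large ball. This changes the operator by a small amount in norm. The remaining operator convolves bounded functions with fixed compact support against smooth kernels in $L^2\cap C_0$, so it is compact. Hence $\cT_U-\cT_0$ is compact, and the spectrum of $\cT_U$ outside the closed unit disc is discrete. A suitable $\kappa$ therefore exists.
\end{proof}

\subsection{Self-similar solutions close to the Oseen vortex}
Fix $\Gamma\ge1$. In this subsection, constants may depend on $\Gamma$ but not on $\eps\in[0,1]$. Define
\[
\Omega(t,r)=\frac{1-e^{-r^2/2t}}{r^2},\qquad A_\eps(t,x)=\Gamma\,\Omega(t+\eps^2x_3^2,r)\,Jx .
\]
The field $A_\eps$ is self-similar, axisymmetric and divergence-free, and $A_0$ is the Oseen vortex. For $\eps>0$, the datum $a_\eps=A_\eps(0,\cdot)$ is homogeneous of degree $-1$ and smooth outside the origin.

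As a function of $(t,x')\in[0,\infty)\times\R^2$, $\Omega$ is smooth away from $(0,0)$ and parabolically homogeneous of degree $-2$. Write $\Omega_\eps=\Omega(t+\eps^2x_3^2,r)$ and $\rho^2=t+\eps^2x_3^2+r^2$. Then
\begin{equation}\label{Abd}
|\partial_3^jA_\eps|\lesssim\eps^j\rho^{-1-j}\ \ (j=0,1,2),\qquad |r\partial_r\Omega_\eps|\lesssim\rho^{-2},\qquad|r\partial_3\Omega_\eps|\lesssim\eps\rho^{-2}.
\end{equation}

The plain energy estimate for \eqref{lin} allows growth like $t^{C\Gamma}$. The next proposition gives an exponent independent of $\Gamma$. It rests on the fact that each axial frequency can be amplified only during a bounded interval of $\log t$, an idea that is also central to the analysis of vortex filaments in \cite{BGH}.

\begin{proposition}\label{energy}
If $\eps$ is small enough, every axisymmetric divergence-free $L^2$ solution of \eqref{lin} with $U=A_\eps$ satisfies
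\[
\norm{w(t)}_2\le C(t/t')^{1/8}\norm{w(t')}_2,\qquad 0<t'\le t .
\]
\end{proposition}

\begin{proof}
Let $L,N$ be constants to be chosen. Take a smooth nondecreasing function $\phi$ with $\phi'=1$ on $[0,N^2]$ and $\phi'=0$ on $[N^2+1,\infty)$. Let $m_t$ be the Fourier multiplier with symbol $\exp(-L\phi(t\xi_3^2))$, and set $y=m_tw$. Then $y$ is axisymmetric and divergence-free, and $\norm y_2$ is comparable to $\norm w_2$. Write $y=y^\flat+y^\sharp$, where $y^\flat$ contains the frequencies $|\xi_3|\le N/\sqrt t$.

Up to a multiple of the identity, $m_t$ is a convolution in $x_3$ with a Schwartz kernel at scale $\sqrt t$. Its commutator with multiplication by $A_\eps$ thus has $L^2$ norm at most $C_{L,N}\sqrt t\,\norm{\partial_3A_\eps}_\infty\le C_{L,N}\eps t^{-1/2}$. The energy identity gives
\begin{equation}\label{en}
\frac12\frac d{dt}\norm y_2^2+\frac12\norm{\nabla y}_2^2+L\norm{\partial_3y^\flat}_2^2
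\le-\int(y\cdot\nabla A_\eps)\cdot y+\frac{C_{L,N}\,\eps}{\sqrt t}\norm y_2\norm{\nabla y}_2 .
\end{equation}
We have $(y\cdot\nabla A_\eps)\cdot y=\Gamma r\,y_\vartheta(y_r\partial_r\Omega_\eps+y_3\partial_3\Omega_\eps)$.

Since $y^\flat$ is axisymmetric and divergence-free, $ry^\flat_r=-\int_0^r\partial_3y_3^\flat\,\bar r\,d\bar r$. Hardy's inequality in the variable $r^2$ gives $\norm{y_r^\flat/r}_2\le\norm{\partial_3y^\flat}_2$. Consequently,
\[
\Big\lVert\frac{y_r}{t+r^2}\Big\rVert_2\le\frac{\norm{\partial_3y^\flat}_2}{\sqrt t}+\frac{\norm{y^\sharp}_2}t\le\frac1{\sqrt t}\Big(\norm{\partial_3y^\flat}_2+\frac{\norm{\nabla y}_2}N\Big).
\]
By \eqref{Abd} and Young's inequality, there is $C_2$, depending only on $\Gamma$, such that
\[
\Big|\int(y\cdot\nabla A_\eps)\cdot y\Big|\le\Big(\frac1{16}+C_2\eps\Big)\frac{\norm y_2^2}t+C_2\norm{\partial_3y^\flat}_2^2+\frac{C_2}{N^2}\norm{\nabla y}_2^2 .
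\]
Choose $L=C_2$ and $N^2=4C_2$, and then take $\eps$ small. Now \eqref{en} yields $\frac12\frac d{dt}\norm y_2^2\le\frac1{8t}\norm y_2^2$, which proves the claim.
\end{proof}

\begin{theorem}\label{self}
For all small $\eps>0$ there is an axisymmetric mild solution $U_\eps(t,x)=t^{-1/2}V_\eps(x/\sqrt t)$ of \eqref{NS} with datum $a_\eps$. The profile $V_\eps$ belongs to $C_0$ and to $L^p$ for all $p>3$. For each $k\ge0$, $\norm{\nabla^kV_\eps}_\infty$ is bounded uniformly in $\eps$, and $V_\eps\to V_0:=A_0(1,\cdot)$ in $C^k_{\rm loc}$ as $\eps\to0$.
\end{theorem}

\begin{proof}
Direct computation gives $\partial_tA_\eps=\frac12(\partial_1^2+\partial_2^2)A_\eps$ and $A_\eps\cdot\nabla A_\eps=-\Gamma^2\Omega_\eps^2\,re_r$. With the pressure $\pi=-\Gamma^2\int_r^\infty\Omega_\eps^2\,\bar r\,d\bar r$, the field $A_\eps$ therefore solves \eqref{NS} with the force
\[
f=\partial_3\pi\,e_3-\tfrac12\partial_3^2A_\eps .
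\]
By homogeneity $|f|\lesssim\eps\rho^{-3}$, so that $\norm{f(t)}_2\lesssim\eps^{1/2}t^{-3/4}$. Since $e^{t\Delta/2}$ maps $L^2$ to $L^\infty$ with norm $Ct^{-3/4}$, the field $F(t)=\int_0^te^{(t-t')\Delta/2}\mathbf Pf(t')\,dt'$ satisfies $\norm F_{\cX_{1/4}}\lesssim\eps^{1/2}$.

The sum $A_\eps+w$ is a mild solution with datum $a_\eps$ provided that
\[
(I-\cK_{A_\eps})w=\cD(w\otimes w)-F .
\]
By Proposition \ref{energy} and the bound $|\cT_U\varphi|_1\le C\norm\varphi_2$, Lemma \ref{inv}(ii) applies uniformly in $\eps$. By \eqref{duh}, $(v,w)\mapsto\cD(v\otimes w)$ is a bounded bilinear map on $\cX_{1/4}$. The contraction principle gives a unique small axisymmetric solution, and $\norm w_{\cX_{1/4}}\lesssim\eps^{1/2}$. The Navier--Stokes scaling acts isometrically on $\cX_{1/4}$, so $w$ is self-similar by uniqueness.

Thus $V_\eps=A_\eps(1)+w(1)$ lies in $C_0\cap L^p$, is bounded uniformly in $\eps$, and converges locally uniformly to $V_0$. The statements about derivatives follow from (F1) in Appendix \ref{sA}.
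\end{proof}

\subsection{Solutions of finite energy}
We now fix $\Gamma$ and $\eps>0$, drop the index $\eps$, and allow constants to depend on both. Let $\chi\in C_c^\infty(\R^3)$ be radial and equal to $1$ near the origin. Since $a$ is tangent to spheres, $\chi(\cdot/R)a$ is divergence-free. A dyadic decomposition shows that
\begin{equation}\label{small}
\norm{\chi(\cdot/R)a}_{H^\alpha}\lesssim R^{\frac12-\alpha},\qquad 0<R\le1,\quad0\le\alpha<\tfrac12 .
\end{equation}
Truncating self-similar solutions by a spectral argument goes back to \cite{JS2}; see also \cite{HWY}.

\begin{proposition}\label{glue}
Let $u_0=v_0+\chi(\cdot/R)a$, where $v_0\in C_c^\infty$ is divergence-free. There are $T\in(0,1]$, $\gamma>0$ and a Leray--Hopf solution $u$ with datum $u_0$ such that Theorem \ref{thm1}{\rm(i)} holds, $u(t)\to u_0$ in $H^\alpha$ as $t\to0$ for every $\alpha<\frac12$, and for $t\le T$
\begin{equation}\label{asym}
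u(t,x)=t^{-1/2}\big(V+W_{\log t}\big)(x/\sqrt t),\qquad\norm{W_s}_\infty+\norm{\nabla W_s}_\infty\le Ce^{\gamma s}.
\end{equation}
\end{proposition}

\begin{proof}
The field $G(t)=e^{t\Delta/2}(u_0-a)$ is bounded in $L^p$ for $3<p\le\infty$. We look for a mild solution $u=U+G+w$, which amounts to
\[
(I-\cK_U)w=\cD(U\otimes G+G\otimes U+G\otimes G)+\cD(G\otimes w+w\otimes G)+\cD(w\otimes w).
\]
Take $\kappa$ from Lemma \ref{inv}(i). Elements of $\cX_\kappa(T)$ extend to $\cX_\kappa$ by $f(t)=(2-t/T)_+f(T)$ for $t>T$. Hence $I-\cK_U$ has a right inverse on $\cX_\kappa(T)$, bounded uniformly in $T$.

We apply \eqref{duh} to the three terms on the right. Since $\norm{U(t)}_4\lesssim t^{-1/8}$ and $\norm{U(t)}_\infty\lesssim t^{-1/2}$, the first has norm $O(T^{3/8-\kappa})$. The second is linear in $w$ with norm $O(T^{1/2})$. The third is quadratic with norm $O(T^{\kappa-1/4})$. For small $T$, the contraction principle gives a solution $w\in\cX_\kappa(T)$.

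It follows that $\norm{u(t)}_p\lesssim t^{-\frac12+\frac3{2p}}$ for $3<p\le\infty$, and that $\norm{W_s}_\infty\lesssim e^{(\kappa-1/4)s}$. By (F1), $u$ is smooth and $\nabla^2W_s$ is bounded. Interpolation gives \eqref{asym}.

In particular $\norm{u\otimes u(t)}_2\lesssim t^{-1/4}$. Thus $u$ solves the Stokes system with datum in $L^2$ and force in $L^2_t\dot H^{-1}$. So $u\in C_tL^2\cap L^2_tH^1$ and the energy equality holds on $[0,T]$. We continue $u$ beyond $T$ by Leray's theorem. Finally, for $0\le\alpha<\frac12$,
\[
\norm{\cD(u\otimes u)(t)}_{\dot H^\alpha}\lesssim\int_0^t(t-t')^{-\frac{1+\alpha}2}\,t'^{-\frac14}\,dt'\lesssim t^{\frac14-\frac\alpha2},
\]
which proves the convergence in $H^\alpha$.
\end{proof}

\section{Ill-posedness of the SDE}\label{s4}

Let $u$ be as in Proposition \ref{glue}. If $X$ solves \eqref{SDE}, then $Z_s=e^{-s/2}X_{e^s}$ satisfies, for $s\le\log T$,
\begin{equation}\label{ZW}
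dZ_s=\big(V(Z_s)+W_s(Z_s)-\tfrac12Z_s\big)ds+d\beta_s ,
\end{equation}
where $d\beta_s=e^{-s/2}dB_{e^s}$ is a Brownian differential. We first study the limiting system
\begin{equation}\label{Z}
dZ_s=\big(V(Z_s)-\tfrac12Z_s\big)ds+d\beta_s,\qquad\dot Q_s=\nabla V(Z_s)Q_s,\quad Q_0=I .
\end{equation}
Note that $\det Q_s=1$. The derivative of $Z_s$ with respect to $Z_0$ is $M_s=e^{-s/2}Q_s$. For both equations, variation of constants gives
\begin{equation}\label{voc}
Z_{s+S}=e^{-S/2}Z_s+\mathcal N,
\end{equation}
where all conditional moments of $\mathcal N$, given the past at time $s$, are bounded uniformly in $s$ and $S$.

By (F2), the process $Z$ in \eqref{Z} has a unique invariant law $\mu$. This law is equivalent to Lebesgue measure, and the stationary process is mixing. By the subadditive ergodic theorem, the constant
\[
\lambda(V)=\lim_{S\to\infty}S^{-1}\log\norm{Q_S}
\]
exists almost surely and in mean under $\PP_\mu$.

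\subsection{The Lyapunov exponent}\label{s41}
For $V=V_0$ we have $Q_s=\operatorname{diag}(Q'_s,1)$ with $Q_s'\in SL_2(\R)$. The rotating frame in the next proof is taken from \cite{LZ}. The link between Lyapunov exponents and Fisher information is that of \cite{BBP,LZ}.

\begin{lemma}\label{planar}
Let $V=V_0$, let $Z$ be stationary, and put $r_s=|Z_s'|$. Let $h\in\R^2$ be a unit vector measurable at time zero, and let $\E'$ denote expectation given the data at time zero and the whole path $r$. There is an absolute constant $c>0$ such that, for all large $\Gamma$, almost surely
\[
\liminf_{S\to\infty}S^{-1}\E'\log|Q_S'h|\ge c\,\Gamma^{1/3}.
\]
\end{lemma}

\begin{proof}
In polar coordinates,
\[
dr=\Big(\frac1{2r}-\frac r2\Big)ds+d\beta^r,\qquad d\vartheta=\Gamma\Omega(1,r)\,ds+\frac{d\beta^\vartheta}r ,
\]
with independent Brownian motions $\beta^r,\beta^\vartheta$. The path $r$ stays positive, is independent of $\beta^\vartheta$, and its law does not depend on $\Gamma$. Put $g=\Gamma r\,\partial_r\Omega(1,r)<0$, and let $\psi$ be the angle from $e_r$ to $Q_s'h$. Since $\nabla V_0=\Gamma\Omega J+g\,e_\vartheta\otimes e_r$,
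\[
d\psi=g\cos^2\psi\,ds-r^{-1}d\beta^\vartheta,\qquad d\log|Q'_sh|=g\sin\psi\cos\psi\,ds .
\]

Given $r$, the angle is a nondegenerate diffusion on the circle. For $s>0$ it has a smooth positive density $f_s$ with respect to the uniform law. Let $H_s=\int f_s\log f_s\ge0$ and $I_s=\int(f_s')^2/f_s$. The Fokker--Planck equation gives $\dot H_s=-\frac12r_s^{-2}I_s+2\E'[g\sin\psi\cos\psi]$. Hence
\begin{equation}\label{fisher}
\E'\log|Q'_Sh|-\E'\log|Q_1'h|\ge-\frac12H_1+\frac14\int_1^Sr_s^{-2}I_s\,ds .
\end{equation}

Call an interval $[j,j+1]$ good if $1\le r_s\le2$ on it. By the ergodic theorem, good intervals have a positive frequency, independent of $\Gamma$. On a good interval $-g$ is comparable to $\Gamma$. We estimate $m=\int_j^{j+1}\E'\cos^2\psi_s\,ds$ there.

Let $\delta=\Gamma^{-1/3}$. Take a smooth $\zeta\ge0$ on the circle with mean $1$, supported in $\{|\cos\psi|\le\delta\}$, with $\zeta\lesssim\delta^{-1}$ and $|\zeta'|\lesssim\delta^{-2}$. It\^o's formula for a periodic primitive of $1-\zeta$ gives
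\[
\Big|\E'\int_j^{j+1}g\cos^2\psi\,(1-\zeta(\psi))\,ds\Big|\lesssim\delta^{-2}.
\]
Since $\zeta\cos^2\psi\lesssim\delta$, we get $\Gamma m\lesssim\Gamma\delta+\delta^{-2}$, that is, $m\lesssim\Gamma^{-1/3}$.

Next, $\int(1-2\cos^2\psi)f_s=\int\sin\psi\cos\psi\,f_s'$. By the Cauchy--Schwarz inequality,
\[
1-2m\le m^{1/2}\Big(\int_j^{j+1}I_s\,ds\Big)^{1/2}.
\]
So $\int_j^{j+1}I_s\,ds\gtrsim\Gamma^{1/3}$ on every good interval, and \eqref{fisher} concludes the proof.
\end{proof}

The direction $e_3$ is not stretched by $V_0$, so a single tangent vector is not suited to a perturbation argument. We follow a line and a plane containing it.

\begin{proposition}\label{lyap}
For all large $\Gamma$, $\liminf_{\eps\to0}\lambda(V_\eps)\ge\frac c3\Gamma^{1/3}$.
\end{proposition}

\begin{proof}
Let $\mathbb F$ be the compact set of orthonormal pairs $(e,n)$ in $\R^3$. Consider the Feller process
\[
\big(Z_s,\ Q_se/|Q_se|,\ Q_s^{-T}n/|Q_s^{-T}n|\big)\in\R^3\times\mathbb F .
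\]
Along it, the derivative of $\log(|Q_se|\,|Q_s^{-T}n|)$ is the function $F_V(z,e,n)=e\cdot\nabla V(z)e-n\cdot\nabla V(z)n$. By \eqref{voc}, for $V=V_\eps$ this process has an invariant law $\nu_\eps$, and the family $(\nu_\eps)$ is tight. Since $\norm{Q^{-1}}\le\norm Q^2$ on $SL_3(\R)$,
\[
3\lambda(V_\eps)\ge\int F_{V_\eps}\,d\nu_\eps .
\]
By Theorem \ref{self}, every limit point $\nu$ as $\eps\to0$ is invariant for $V_0$, and the integrals converge along the corresponding sequence. It remains to bound $\int F_{V_0}d\nu$ from below.

For $V_0$ we have $|Q_Se|^2=|Q_S'e'|^2+e_3^2$ and $|Q_S^{-T}n|^2=|Q_S'n'^\perp|^2+n_3^2$. By concavity of the logarithm,
\[
\int F_{V_0}\,d\nu\ge\frac1S\,\E_\nu\Big[|e'|^2\log\frac{|Q_S'e'|}{|e'|}+|n'|^2\log\frac{|Q_S'n'^\perp|}{|n'|}\Big].
\]
Orthonormality gives $|e'|^2+|n'|^2\ge1$, and both logarithms are bounded by $C\Gamma S$. Let $S\to\infty$ and apply Lemma \ref{planar} and Fatou's lemma.
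\end{proof}

Thus $\lambda=\lambda(V)$ can be made as large as we wish. From now on $V=V_\eps$ with $\eps>0$ and $\lambda\ge1$. We take $\eps$ so small that $V$, like $V_0$, has nonzero swirl. The next lemma follows the method of Furstenberg and Kifer \cite{FuK}.

\begin{lemma}\label{irred}
Every invariant law $\nu$ of $(Z_s,Q_se/|Q_se|)$ on $\R^3\times\mathbb S^2$ satisfies $\int e\cdot\nabla V(z)e\,d\nu=\lambda$.
\end{lemma}

\begin{proof}
We may assume that $\nu$ is ergodic. The integral, say $\lambda'$, is then the almost sure growth rate of $|Q_Se|$ for $\nu$-a.e.\ $(z,e)$. So $\lambda'\le\lambda$. Suppose that $\lambda'<\lambda$, and consider the subspaces
\[
E(z)=\Big\{e:\ \limsup_{S\to\infty}S^{-1}\log|Q_Se|\le\lambda'\quad\PP_z\text{-a.s.}\Big\}.
\]
For almost every $z$, $E(z)$ is nonzero and proper. By the Markov property, $Q_sE(z)\subset E(Z_s)$ almost surely. The law of $Z_s$ is equivalent to Lebesgue measure. Hence $\dim E(z)$ equals a constant $d_0$ almost everywhere, and the inclusion is an equality whenever $\dim E(z)=d_0$.

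Let $z,\bar z$ be two such points, and let $\delta>0$. By Girsanov's theorem, the law under $\PP_z$ of the path $Z_s+(1-s/\delta)(\bar z-z)$, $s\le\delta$, is equivalent to the law of $Z|_{[0,\delta]}$ under $\PP_{\bar z}$. This path also ends at $Z_\delta$. Hence $Q_\delta E(z)=\bar Q_\delta E(\bar z)$ for two matrices within $O(\delta)$ of the identity. Letting $\delta\to0$, we find that $E(z)=E$ is almost everywhere constant. Differentiating $Q_sE=E$ at $s=0$ gives $\nabla V(z)E\subset E$ for almost all $z$, hence for all $z$.

The component of $V$ orthogonal to $E$ is then constant along $E$. As $V\in C_0$, it vanishes. The span of the values of $V$ is thus a proper subspace. It is invariant under rotations about the axis, and $V$ has nonzero swirl, so it is the horizontal plane. Therefore $U_3=0$, and $U_r=0$ by incompressibility. The equations \eqref{NS} now give $\partial_3\pi=0$ and $\partial_r\pi=U_\vartheta^2/r$. Hence $|V|$ does not depend on $x_3$, which contradicts $0\ne V\in C_0$.
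\end{proof}

\subsection{Weak solutions that are not strong}

\begin{proof}[Proof of Theorem \ref{thm1}{\rm(i)} and {\rm(ii)}]
Take $u$ from Proposition \ref{glue} with $v_0=0$ and $R=1$. Then (i) holds.

\emph{Step 1. Existence and uniqueness in law.} Since $\norm{u(t)}_\infty\lesssim t^{-1/2}$, the solutions started from the origin at times $\tau\to0$ are tight. The drift is continuous for $t>0$, so any limit is a weak solution.

Every solution from the origin satisfies $|X_t|\le C\sqrt t+|B_t|$. Hence the moments of $Z_s$ are bounded uniformly in $s$. Applying the contraction in (F2) on $[s-j,s]$ and letting $j\to\infty$ shows that the law of $Z_s$ is the same for all solutions. Since $u$ is Lipschitz at positive times, uniqueness in law follows. By (F2), the densities of $Z_s$ are also uniformly bounded.

\emph{Step 2. Uniform expansion.} Let $K=\norm{\nabla V}_\infty+1$ and $\Theta(z)=(K+1)\log(1+|z|^2)$. We claim that there is $S$ such that, for \eqref{Z},
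\begin{equation}\label{drift}
\E_z\big[\log|M_Se|+\Theta(z)-\Theta(Z_S)\big]\ge2\qquad\text{for all }z\in\R^3,\ |e|=1 .
\end{equation}
Put $S_0=\min\{S,\log(1+|z|^2)\}$. By \eqref{voc}, $\Theta(z)-\E_z\Theta(Z_S)\ge(K+1)S_0-C$. Also $\log|M_{S_0}e|\ge-KS_0$.

If $S_0<S$, then $\E_z|Z_s|^2\le C$ for $s\ge S_0$. The laws of $(Z_s,Q_se/|Q_se|)$, averaged over $[S_0,S]$, thus form a tight family. Every limit point as $S-S_0\to\infty$ is invariant. By Lemma \ref{irred} and $\lambda-\frac12\ge\frac12$,
\[
\E_z\big[\log|M_Se|-\log|M_{S_0}e|\big]\ge\tfrac14(S-S_0)-C,
\]
uniformly in $z$ and $e$. The left side of \eqref{drift} is therefore at least $\frac14S-C$, and the claim follows.

\emph{Step 3. A negative moment of the distance.} We use a Lyapunov function of the type introduced in \cite{BS}. Let $Z$ and $Z+h$ be solutions of \eqref{ZW} coming from the origin, driven by the same noise on $[s,s+S]$, with $h_s\neq0$. Set
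\[
\Xi=\log\frac{|h_{s+S}|}{|h_s|}+\Theta(Z_s)-\Theta(Z_{s+S}).
\]
By \eqref{voc} and the Lipschitz bound on the drift, $\E[e^{|\Xi|}\mid\mathcal F_s]\le C$.

The function $\Theta$ is Lipschitz, $\nabla^2V$ is bounded, and $W_s\to0$ in $C^1$ as $s\to-\infty$. Gronwall's inequality thus gives $\delta>0$ and $s_*$ with the following property. If $s+S\le s_*$ and $|h_s|\le\delta$, then $\Xi$ differs by at most $1$ from the random variable in \eqref{drift}, taken with $z=Z_s$, $e=h_s/|h_s|$ and the same noise. In that case $\E[\Xi\mid\mathcal F_s]\ge1$. By Taylor expansion, $\E[e^{-\theta\Xi}\mid\mathcal F_s]\le1-\theta/2$ for a fixed small $\theta\in(0,1)$.

Let $\Psi_s=|h_s|^{-\theta}e^{\theta\Theta(Z_s)}$, so that $\Psi_{s+S}=\Psi_se^{-\theta\Xi}$. The event $|h_s|>\delta$ contributes at most $C\,\E e^{\theta\Theta(Z_s)}\le C$ to $\E\Psi_{s+S}$. Therefore
\begin{equation}\label{foster}
\E\Psi_{s+S}\le(1-\theta/2)\,\E\Psi_s+C,\qquad s+S\le s_* .
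\end{equation}

\emph{Step 4. Conclusion.} Suppose that $X$ is a strong solution on $[0,T_0]$. We may assume that $t_*=e^{s_*}\le T_0$. Let $\tau=e^{s_*-jS}$. Resample independently the increments of $B$ on $[0,\tau]$, and let $\bar X$ be the same functional of the new Brownian motion. The $\sigma$-fields generated by the increments after $\tau$ increase to $\sigma(B)$ as $j\to\infty$. Hence $\bar X_{t_*}\to X_{t_*}$ in probability.

On the other hand, $X_\tau$ and $\bar X_\tau$ are independent. The bounds of Step 1 give $\E\Psi_{\log\tau}\le C$ for this pair. Iterating \eqref{foster}, we obtain $\E|\bar X_{t_*}-X_{t_*}|^{-\theta}\le C$ uniformly in $j$, a contradiction. Pathwise uniqueness fails by the Yamada--Watanabe theorem.
\end{proof}

\section{Loss of Sobolev regularity}\label{s5}

\subsection{Separation of trajectories}
In the next proposition, the sign $+$ is used for the flow and the sign $-$ for its inverse.

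\begin{proposition}\label{sep}
Let $N\ge1$ and $\lambda(V)\ge4N+1$. Let $u$ and $T$ be as in Proposition \ref{glue}, where $T$ may be decreased at will. For each sign and all small $\tau$, there are a number $\delta\le\tau^N$ and random points $x,y$, depending only on $B|_{[0,T/2]}$ and on variables independent of $B$, with the following properties.
\begin{enumerate}
\item[(a)] Given $B$, the pair $(x,y)$ has a density bounded by $C\tau^{-3}\delta^{-3}$.
\item[(b)] The laws of $X_{\tau,T}(x)$ and $X_{\tau,T}(y)$ have densities bounded by $C$.
\item[(c)] With probability tending to $1$ as $\tau\to0$, we have $|x|,|y|\le2\sqrt\tau$ and
\begin{align*}
|x-y|&\le\delta/\tau,&|X_{\tau,T}(x)-X_{\tau,T}(y)|&\ge\tau^3&&\text{for the sign }+,\\
|x-y|&\ge\tau^3,&|X_{\tau,T}(x)-X_{\tau,T}(y)|&\le\delta/\tau&&\text{for the sign }-.
\end{align*}
\end{enumerate}
The constant $C$ does not depend on $\tau$.
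\end{proposition}

\begin{proof}
Choose $K\ge2$ with $\norm{\nabla u(t)}_\infty\le K/t$, and put $t_1=\tau^{1/K}$. Between the times $t_1$ and $T$, distances change by a factor at most $1/\tau$. Let $s_0=\log\tau$, $s_1=\log t_1$ and $S=s_1-s_0$, so that $\tau\le e^{-S}\le\sqrt\tau$.

Let $\ell=\lim_{s\to\infty} s^{-1}\log\norm{M_s^{\pm1}}$ under $\PP_\mu$, according to the sign. For $+$ it equals $\lambda-\frac12$. For $-$ it is at least $\lambda/2$, because $\norm Q\le\norm{Q^{-1}}^2$. In both cases $\ell\ge2N$. Set
\[
\eta=\min\Big\{\frac16,\frac\gamma{4K}\Big\},\qquad\delta=e^{-(\ell+5\eta)S}\le\tau^N .
\]

Let $x/\sqrt\tau$ and $\xi$ be uniform in the unit ball, independent of each other and of $B$. Define $y$ by
\[
y=x+\sqrt\tau\,\delta\xi\quad\text{for }+,\qquad X_{\tau,t_1}(y)=X_{\tau,t_1}(x)+\sqrt{t_1}\,\delta\xi\quad\text{for }-.
\]
Then (a) holds because $X_{\tau,t_1}$ preserves volume. Property (b) follows from (F2), since $t_1\le T/2$ and $u$ is bounded on $[T/2,T]$.

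Let $Z$ and $Z+h$ be the two trajectories in similarity variables. Since $e^{\gamma s_1}\le e^{-4\eta S}$, \eqref{asym} gives, on $[s_0,s_1]$,
\[
\big|\dot h-(\nabla V(Z_s)-\tfrac12)h\big|\le C\big(|h|+e^{-4\eta S}\big)|h| .
\]
By Girsanov's theorem, the law of $Z$ on $[s_0,s_1]$ is within $Ce^{\gamma s_1}$, in total variation, of the law of \eqref{Z} started uniformly in the unit ball. The latter is absolutely continuous with respect to $\PP_\mu$. So the bounds of Lemma \ref{temper} hold along $Z$ with probability tending to $1$.

Let $M$ be the propagator of $\nabla V(Z_s)-\frac12$ from $s_0$ to $s_1$. Since $\xi$ is independent of $Z$, we also have $|M^{\pm1}\xi|\ge e^{-\eta S/2}\norm{M^{\pm1}}$ with probability tending to $1$. On these events Lemma \ref{ode} applies, forward from $s_0$ for the sign $+$ and backward from $s_1$ for the sign $-$. At the other end of the interval it gives $\tau/2\le|h|\le1$. Returning to the original variables, we obtain (c).
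\end{proof}

\subsection{Generic initial data}
For a measure-preserving bijection $\Phi$, a ball $D$ and $\sigma\in(0,1)$, define
\[
\mathcal I^+_{\sigma,D}(\Phi)=\iint_{D\times D}\frac{|\Phi(x)-\Phi(y)|}{|x-y|^{3+\sigma}}\,dx\,dy,\qquad
\mathcal I^-_{\sigma,D}(\Phi)=\iint_{D\times D}\frac{|x-y|}{|\Phi(x)-\Phi(y)|^{3+\sigma}}\,dx\,dy .
\]
These are the $W^{\sigma,1}$ seminorms of $\Phi$ on $D$ and of $\Phi^{-1}$ on $\Phi(D)$. For an integer $k\ge2$, let $\mathcal O(\sigma,D,k)$ be the interior in $H^\alpha_{\dv}$ of the set of data with the following property: for every Leray--Hopf solution there is an event of probability at least $1-1/k$ on which
\begin{equation}\label{big}
\mathcal I^\pm_{\sigma,D}(X_t)\ge k\qquad\text{for both signs and all }t\in[1/k,k].
\end{equation}

\begin{proposition}\label{dense}
The open set $\mathcal O(\sigma,D,k)$ is dense in $H^\alpha_{\dv}$.
\end{proposition}

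\begin{proof}
By translation, we may assume that $D$ is centered at the origin. Put $N=11/\sigma$, and choose $V$ with $\lambda(V)\ge4N+1$. Let $v_0\in C_c^\infty$ be divergence-free; such fields are dense in $H^\alpha_{\dv}$. Take $u$ from Proposition \ref{glue}, with $T\le1/k$. By \eqref{small}, $u_0$ is arbitrarily close to $v_0$ when $R$ is small. Since $u(\tau)\to u_0$ in $H^\alpha$, it suffices to show that $u(\tau)\in\mathcal O(\sigma,D,k)$ for all small $\tau$.

Let $v^n$ be arbitrary Leray--Hopf solutions with $v^n(0)\to u(\tau)$ in $L^2$. Let $Y^n$ be their flows, driven by $B_{\tau+\cdot}-B_\tau$. We must prove that, for large $n$, \eqref{big} holds for $Y^n$ with probability at least $1-1/k$. Fix a sign, take $x,y,\delta$ from Proposition \ref{sep}, and write $T'=T-\tau$.

\emph{Step 1. Comparison up to time $T'$.} The field $u$ is bounded and Lipschitz on $[\tau,T]$. By Gronwall's inequality, preservation of measure, and (F3), for every path of $B$,
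\begin{equation}\label{close}
\norm{Y^n_{T'}-X_{\tau,T}}_2\le C_\tau\int_0^{T'}\norm{v^n(t)-u(\tau+t)}_2\,dt\longrightarrow0 .
\end{equation}
Together with (a), this shows that $Y^n_{T'}(x)\to X_{\tau,T}(x)$ in probability.

The laws of these points also converge in total variation. Indeed, $\Phi_n=X_{\tau,T}\circ(Y^n_{T'})^{-1}$ preserves measure, and $\norm{\Phi_n-\mathrm{id}}_2\to0$ by \eqref{close}. Approximating by compactly supported Lipschitz functions, we get $\norm{f\circ\Phi_n-f}_1\to0$ for every $f\in L^1$. Apply this to the conditional density of $X_{\tau,T}(x)$ given $B$, and use dominated convergence. The same statements hold for $y$.

\emph{Step 2. Later times.} Let $g_n$ be the function given by (F4) for $v^n$ on $[T',k]$. It depends only on the increments of $B$ after time $T$, so it is independent of $Y^n_{T'}(x)$ and $Y^n_{T'}(y)$. The energy inequality gives $\norm{g_n}_2^2\lesssim k\norm{v^n(0)}_2^2$. By Step 1, property (b) and Chebyshev's inequality,
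\[
\limsup_{n\to\infty}\PP\big(g_n(Y^n_{T'}(x))+g_n(Y^n_{T'}(y))>L\big)\le\frac{Ck\norm{u_0}_2^2}{L^2}.
\]
Choose $L$ so that the right side is less than $1/(8k)$. The essential point is that $L$ does not depend on $\tau$. Outside this event, and for all $t\in[T',k]$, the distance $|Y^n_t(x)-Y^n_t(y)|$ stays within a factor $e^L$ of its value at time $T'$.

\emph{Step 3. The seminorms.} Let $\tau$ be small and then $n$ large. By (c) and the previous steps, with probability at least $1-1/(4k)$ we have $x,y\in D$ and
\begin{equation}\label{good}
\text{the integrand of }\mathcal I^\pm_{\sigma,D}(Y^n_t)\text{ at }(x,y)\text{ is at least }c_L\,\tau^3(\delta/\tau)^{-3-\sigma}\text{ for all }t\in[T',k].
\end{equation}
By Markov's inequality, the conditional probability of this event given $B$ is at least $\frac12$, except on an event of probability at most $1/(2k)$. By (a), the pairs in $D\times D$ satisfying \eqref{good} then have Lebesgue measure at least $c\,\tau^3\delta^3$. Therefore, for all $t\in[T',k]$,
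\[
\mathcal I^\pm_{\sigma,D}(Y^n_t)\ge c\,\tau^{10}\delta^{-\sigma}\ge c\,\tau^{10-N\sigma}=c/\tau ,
\]
with $c>0$ independent of $\tau$. This exceeds $k$ for small $\tau$. Combining the two signs finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $\mathcal G$ be the intersection of the sets $\mathcal O(\sigma,D,k)$ over all $k$, all rational $\sigma$, and all balls with rational center and radius. By Baire's theorem it is a dense $G_\delta$ set.

Take a Leray--Hopf solution with datum in $\mathcal G$. For each such $\sigma$ and $D$, almost surely \eqref{big} holds for infinitely many $k$. Hence $\mathcal I^\pm_{\sigma,D}(X_t)=\infty$ for all $t>0$. The set $X_t(D)$ is essentially bounded by (F5), so $X_t^{-1}\notin W^{\sigma,1}_{\rm loc}$. General $\sigma$ and $D$ follow by inclusion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}{\rm(iii)}]
Choose $V$ as in the proof of Proposition \ref{dense}, and recall that $v_0=0$. Since $|\nabla u_0|\lesssim|x|^{-2}$, we have $\norm{\nabla e^{t\Delta/2}u_0}_2\lesssim t^{-1/4}$. Together with $\norm{u\otimes u(t)}_2\lesssim t^{-1/4}$ and the energy estimate for the Stokes system, this gives $\int_0^\tau\norm{\nabla u}_2^2\lesssim\tau^{1/2}$. So the function $g$ given by (F4) on $[0,\tau]$ satisfies $\norm g_2^2\lesssim\tau^{3/2}$.

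Take $x,y$ from Proposition \ref{sep}, with the sign $+$ and with $t$ in place of $T$. Set $\bar x=X_\tau^{-1}(x)$ and $\bar y=X_\tau^{-1}(y)$. This pair still satisfies (a). Given $B$, each of the two points has a density bounded by $C\tau^{-3/2}$. Hence $\PP(g(\bar x)+g(\bar y)>L)\lesssim L^{-2}$, uniformly in $\tau$. Outside this event $|\bar x-\bar y|\le e^L|x-y|$. Moreover $|\bar x|,|\bar y|\le C\sqrt\tau+|B_\tau|$.

As in Step 3 above, we obtain $\mathcal I^+_{\sigma,D}(X_t)\ge c_L/\tau$ with probability at least $1-CL^{-2}-o(1)$. Let $\tau\to0$, and then $L\to\infty$.
\end{proof}

\appendix
\section{Known facts and some lemmas}\label{sA}

We use the following standard results.

\medskip\noindent
(F1) If a mild solution of \eqref{NS} satisfies $\sqrt t\,\norm{u(t)}_\infty\le C_1$ on $(0,T]$, then it is smooth there and $t^{(k+1)/2}\norm{\nabla^ku(t)}_\infty\le C(k,C_1)$. This is \cite[Proposition 4.1]{KNSS} after rescaling.

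\medskip\noindent
(F2) The transition density of Brownian motion with a bounded drift has two-sided Gaussian bounds on bounded time intervals \cite{Ar}. After the change of variables of Section \ref{s4}, the time-one kernels of \eqref{ZW} and \eqref{Z} therefore have uniformly bounded positive densities, and satisfy a uniform Doeblin condition on every ball. By \eqref{voc} they also satisfy a uniform Lyapunov condition for $|z|^2$. By \cite[Theorem 1.3]{HM}, they contract one total variation distance with weight $1+c|z|^2$, by a common factor less than $1$.

\medskip\noindent
(F3) If $u,v$ are Leray--Hopf solutions and $u$ is bounded on $[0,T]$, then $\norm{v(t)-u(t)}_2\le C\norm{v(0)-u(0)}_2$ on $[0,T]$, where $C$ depends only on $T$ and $\sup|u|$. See \cite{Ser}.

\medskip\noindent
(F4) Let $X$ be the flow of a Leray--Hopf solution $u$, and let $0\le t_0<t_1$. With $\mathcal M$ the maximal operator and $C$ a suitable absolute constant, put $g(x)=C\int_{t_0}^{t_1}\mathcal M|\nabla u|(t,X_{t_0,t}(x))\,dt$. Then, for each path of $B$, $\norm g_2\lesssim\int_{t_0}^{t_1}\norm{\nabla u}_2\,dt$, and for almost all $(x,y)$,
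\[
\sup_{t_0\le t\le t_1}\Big|\log\frac{|X_{t_0,t}(x)-X_{t_0,t}(y)|}{|x-y|}\Big|\le g(x)+g(y).
\]
This is the basic estimate of \cite{CDL}. It follows from preservation of measure and the inequality $|u(x)-u(y)|\le C|x-y|(\mathcal M|\nabla u|(x)+\mathcal M|\nabla u|(y))$.

\medskip\noindent
(F5) Leray--Hopf solutions belong to $L^1([0,T],L^\infty_x)$ for every $T$; see \cite{FGT,Gal}. Indeed, $\norm{e^{t\Delta/2}u_0}_\infty\lesssim t^{-3/4}$. The product law gives $u\otimes u\in L^1_t\dot B^{1/2}_{2,1}$, and so $\cD(u\otimes u)\in L^1_t\dot B^{3/2}_{2,1}\subset L^1_tL^\infty_x$.

\medskip
The last two lemmas are elementary versions of arguments from Pesin theory. In the first one, $M(s,s')=M_sM_{s'}^{-1}$ is associated with \eqref{Z}.

\begin{lemma}\label{temper}
Fix a sign, let $\ell=\lim_{s\to\infty} s^{-1}\log\norm{M_s^{\pm1}}$, and let $\eta>0$. Then $\PP_\mu$-almost surely, for all large $S$,
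\[
\norm{M(S,0)^{\pm1}}\ge e^{(\ell-\eta/2)S},\qquad\norm{M(s,s')^{\pm1}}\le e^{\ell(s-s')+\eta S}\quad(0\le s'\le s\le S).
\]
\end{lemma}

\begin{proof}
The first bound follows from the definition of $\ell$. For the second, choose $m$ such that the stationary sequence $b_j=\log\norm{M(jm+m,jm)^{\pm1}}$ has mean $\bar b\le(\ell+\eta/2)m$. By Birkhoff's theorem, $\sum_{j<i}b_j=i\bar b+o(S)$ uniformly in $i\le S/m$. By submultiplicativity, $\log\norm{M(s,s')^{\pm1}}$ is at most a constant plus the sum of the $b_j$ over the blocks contained in $[s',s]$. It is thus at most $(\ell+\eta/2)(s-s')+o(S)$.
\end{proof}

\begin{lemma}\label{ode}
Given $\ell,\eta,C_1>0$, the following holds for all large $S$. Let $\Lambda$ be a continuous matrix function on $[0,S]$ whose propagator satisfies $\norm{M(s,s')}\le e^{\ell(s-s')+\eta S}$ for $s'\le s$. Let $\delta=e^{-(\ell+5\eta)S}$, and let $|\xi|\le1$ satisfy $|M(S,0)\xi|\ge e^{(\ell-\eta)S}$. If
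\[
|\dot h-\Lambda h|\le C_1\big(|h|+e^{-4\eta S}\big)|h|,\qquad h(0)=\delta\xi,
\]
then $\frac12e^{-6\eta S}\le|h(S)|\le1$.
\end{lemma}

\begin{proof}
As long as $|h(s)|\le2\delta e^{\ell s+\eta S}$, we have $|h(s)|\le2e^{-4\eta S}$, and Duhamel's formula gives
\[
|h(s)-\delta M(s,0)\xi|\le6C_1S\,\delta\,e^{\ell s-2\eta S}.
\]
For large $S$ the right side is at most $\frac12\delta e^{\ell s-\eta S}$. The assumed bound therefore persists on all of $[0,S]$. At $s=S$ we obtain $|h(S)|\le1$ and $|h(S)|\ge\frac12\delta e^{(\ell-\eta)S}=\frac12e^{-6\eta S}$.
\end{proof}

\end{document}
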